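\documentclass[a4paper,11pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sB}{\mathsf B}
\newcommand{\sD}{\mathsf D}
\newcommand{\sE}{\mathsf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\gap}{gap}
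\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Absence of collisions for finite-strain viscoelastic solids in a three-dimensional viscous fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider viscoelastic bodies of arbitrary smooth shape that undergo large deformations in a three-dimensional container filled with an incompressible Navier--Stokes fluid, with no-slip conditions on all surfaces. The bodies consist of a frame-indifferent Kelvin--Voigt material whose energy controls derivatives of order $k\geq4$, the lowest integer order that bounds the curvature of the interface. We prove that no weak solution reaches the wall, a collision between bodies, or self-contact in finite time. Consequently, weak solutions exist globally for data of any size. The proof tests the momentum balance with a weighted mean-curvature field. In the fluid, this gives the time derivative of a weighted integral of the inverse gap width. In the solid, the hyperstress has a favorable sign.
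\end{abstract}

\noindent\textbf{MSC2020:} 74F10, 35Q30, 35Q74, 35R35, 74A30, 76D08\\
\textbf{Keywords:} Fluid-structure interaction, no-contact paradox, finite strain, nonsimple material, Kelvin--Voigt rheology, global weak solution

\section{Introduction}

When a body approaches a wall or another body in a viscous liquid, the liquid between them has to leave through an ever thinner gap. Lubrication theory predicts that, under no-slip conditions, the resulting resistance prevents contact in finite time. This is known as the Cox--Brenner paradox. For soft bodies such as cells, gels or valves, the question also concerns global solvability, since the usual formulation of the problem breaks down when the interface touches itself or the wall.

In this paper we prove the absence of contact for deformable bulk solids in three dimensions. Both phases have inertia, the solid may stretch and slide in all directions, and there is no assumption of symmetry, convexity or smallness. The solid is a nonsimple material whose stored energy contains the term $|\nabla^ky|^2$ with $k\geq4$. Its viscosity is the usual first-order, frame-indifferent one.

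For rigid bodies, the absence of collisions was proved in particular geometries, see Hillairet~\cite{Hil} and Hillairet and Takahashi~\cite{HT09}. It can fail for rough bodies~\cite{GVH}. In three dimensions it can even fail for a ball in a suitably shaped container~\cite{HT10}. For deformable structures, the no-contact theorems known to us concern a beam that moves vertically above a planar fluid. They are due to Grandmont and Hillairet~\cite{GH} and, recently, to Liu~\cite{Liu} for an undamped beam. For bulk solids at finite strain, Bene\v sov\'a, Kampschulte and Schwarzacher~\cite{BKS} constructed weak solutions up to the first contact, using a second-grade energy. Compressible fluids and slip conditions are treated in~\cite{BrKS,CKS}. For compressible fluids, solutions with a defect measure can be continued past possible contacts~\cite{KMT}. That smooth deformable bodies do not collide in an incompressible fluid is expected in~\cite{GSST} and supported by computations~\cite{Corti}. To our knowledge it has not been proved for any model of a three-dimensional body with unrestricted deformations.

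Our setting is related to the approach of Eiter and Schmeller~\cite{ES} to viscoelasticity with phase separation and moving boundary data, which builds on~\cite{HK,MR,FM}. There, a higher-gradient bound and an integral bound for a negative power of $\det\nabla y$ exclude local collapse. The frame-indifferent viscosity provides regularity in time, and the moving boundary data are removed by composition with a map of the ambient space. We use the last two devices, with a monolithic time-incremental scheme, to construct local solutions. The main step, a lower bound for the width $h$ of the fluid gap, resembles the first device. A nonnegative $C^2$ function of two variables cannot vanish if $\int h^{-1}$ is finite. However, this integral is not part of the energy, so a bound for it has to be extracted from the equations.

For the beam, such a bound is obtained in~\cite{GH} by testing with the second derivative of the height, in analogy with the thin-film entropy of Bernis and Friedman~\cite{BF}. We borrow this idea and the cubic velocity profile in the gap from~\cite{Hil,GH}. A bulk solid causes three further difficulties. First, tangential stretching changes $\int h^{-1}$ at a rate that the dissipation does not control. We cancel this term by weighting $h^{-1}$ with the product of the material surface densities of the two sides. Second, the test function loses two derivatives, whereas the hyperstress acts only on functions as smooth as $y$. We choose its tangential part so that a G\aa rding inequality holds. Third, the fluid inertia has to be estimated uniformly in $h$, although the time derivative of the test function is only a distribution.

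\paragraph{Outline}
Section~\ref{sec:main} contains the model and the results. In Section~\ref{sec:prelim} we derive the energy bounds, transform the problem to a fixed domain, and describe configurations close to contact. Local solutions are constructed in Section~\ref{sec:discrete}. The gap is estimated in Section~\ref{sec:gap}, and the proofs are completed in Section~\ref{sec:final}.

\paragraph{Notation}
We write $(\nabla u)_{ab}=\partial_bu_a$ and $e(u)=\frac12(\nabla u+\nabla u^T)$. Vectors in $\R^3$ are split as $w=(w',w_3)$, and $B_r$ is the open disc of radius $r$ about $0$ in $\R^2$. A dot denotes the full contraction of two tensors. We abbreviate $L^p(I;X)$ by $L^pX$ when the time interval is clear.

\section{Main results}\label{sec:main}

\subsection{The model}

Let $\Omega\subset\R^3$ be the container and $S\subset\R^3$ the reference configuration of the solid. Given the deformation $y(t)\colon S\to\Omega$, the fluid fills $\Omega_f(t)=\Omega\setminus y(t,\overline S)$. With the velocity $u$, the pressure $\pi$ and an external acceleration $g$, the equations are
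\begin{equation}\label{eq:pde}
\begin{aligned}
\rho_s\partial_t^2y-\dv\big[\partial_FW(\nabla y)+\partial_{\dot F}V(\nabla y,\nabla\partial_ty)\big]+\lambda(-\Delta)^ky&=\rho_s\,g\circ y&&\text{in }S,\\
\rho_f(\partial_tu+\nabla u\,u)-\mu\Delta u+\nabla\pi=\rho_fg,\qquad\dv u&=0&&\text{in }\Omega_f(t),\\
u\circ y=\partial_ty\ \text{ on }\partial S,\qquad u&=0&&\text{on }\partial\Omega.
\end{aligned}
\end{equation}
On the interface we also impose the balance of tractions and the natural conditions for the hyperstress. These are encoded in the weak formulation~\eqref{eq:weak}.

\subsection{Assumptions}

\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} The sets $\Omega$ and $S$ are nonempty, bounded and open with $C^\infty$ boundary, and $\Omega$ is connected. The constants $\rho_s,\rho_f,\mu,\lambda$ are positive, and $k\geq4$ is an integer.
\item\label{A2} $W\in C^1(\mathrm{GL}_+(3))$, and $W(F)\geq c(\det F)^{-3}$ for some $c>0$.
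\item\label{A3} $V(F,\dot F)=\frac12\dot C\cdot\mathbb D(C)\dot C$ with $C=F^TF$ and $\dot C=\dot F^TF+F^T\dot F$. The tensor $\mathbb D(C)$ depends continuously on $C$ and is symmetric and positive definite on symmetric matrices.
\item\label{A4} $g\colon[0,\infty)\times\overline\Omega\to\R^3$ is bounded and continuous.
\end{enumerate}
The set $S$ may have several components, so several bodies are allowed. Adding a constant to $W$ changes nothing, and no convexity of $W$ is needed. The model is frame-indifferent whenever $W$ is.

\subsection{Functional setup}

Recall that $H^k(S)\subset C^{2,1/2}(\overline S)$. The deformations without contact and their energy are
\begin{gather*}
\cY=\{y\in H^k(S;\R^3)\mid \det\nabla y>0\text{ on }\overline S,\ y\text{ injective on }\overline S,\ y(\overline S)\subset\Omega\},\\
\cE(y)=\int_SW(\nabla y)+\frac\lambda2|\nabla^ky|^2 .
\end{gather*}
We measure the distance from contact by $\gap(y)=\inf_{\overline S}\mathfrak d_y$, where
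\[
\mathfrak d_y(X)=\min\Big\{\dist(y(X),\partial\Omega),\ \inf_{X'\in\overline S\setminus\{X\}}\frac{|y(X)-y(X')|}{|X-X'|}\Big\}.
\]
We extend $u$ to the solid by $u\circ y=\partial_ty$. The density is $\rho=\rho_f$ in the fluid and $\rho\circ y=\rho_s/\det\nabla y$ in the solid. For a field $\phi$ on $\Omega$ we put $\xi=\phi\circ y$ and
\begin{align*}
\cS(\phi)&=2\mu\int_{\Omega_f}e(u)\cdot e(\phi)+\int_S\big[(\partial_FW+\partial_{\dot F}V)\cdot\nabla\xi+\lambda\nabla^ky\cdot\nabla^k\xi\big]-\int_\Omega\rho g\cdot\phi,\\
\mathcal D(y,u)&=2\mu\int_{\Omega_f}|e(u)|^2+2\int_SV(\nabla y,\nabla(u\circ y)).
\end{align*}
We call $\phi$ \emph{admissible} if $\phi\in L^\infty W^{1,6}_0(\Omega)$, $\xi\in L^\infty H^k(S)$ and $\dv\phi=0$ in $\Omega_f(t)$. A \emph{test function} on $[0,T)$ is an admissible field with $\partial_t\phi\in L^2L^2(\Omega)$ whose time support is compact in $[0,T)$.

\subsection{Absence of contact and global existence}

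Let $y_0\in\cY$ and $u_0\in L^2(\Omega;\R^3)$, and set $\cE_0=\cE(y_0)+\frac12\int_\Omega\rho(0)|u_0|^2$. A pair $(y,u)$ is a \emph{weak solution} of~\eqref{eq:pde} on $[0,T)$ if:
\begin{enumerate}[label=(\roman*)]
\item on compact subintervals, $y\in L^\infty H^k(S)\cap H^1H^1(S)$ and $u\in L^\infty L^2(\Omega)\cap L^2H^1_0(\Omega)$;
\item $y(0)=y_0$, $y(t)\in\cY$ for all $t<T$, $\partial_ty=u\circ y$ in $S$, and $\dv u=0$ in $\Omega_f(t)$;
\item every test function satisfies
\begin{equation}\label{eq:weak}
\int_0^T\cS(\phi)=\int_0^T\!\!\int_\Omega\rho u\cdot(\partial_t\phi+\nabla\phi\,u)+\int_\Omega\rho(0)u_0\cdot\phi(0);
\end{equation}
\item for a.a.\ $t\in(0,T)$,
\begin{equation}\label{eq:energy}
\cE(y(t))+\frac12\int_\Omega\rho|u|^2(t)+\int_0^t\mathcal D(y,u)\leq\cE_0+\int_0^t\!\!\int_\Omega\rho g\cdot u .
\end{equation}
\end{enumerate}
This definition permits contact as $t\uparrow T$. Our first result excludes it.

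\begin{theorem}[Absence of contact]\label{thm:contact}
Assume \ref{A1}--\ref{A4}. For all $T,E_0,d_0\in(0,\infty)$ there is $c>0$ with the following property. Every weak solution on an interval $[0,T')$, $T'\leq T$, with $\cE_0\leq E_0$ and $\gap(y_0)\geq d_0$ satisfies
\[
\gap(y(t))\geq c\qquad\text{for all }t\in[0,T').
\]
\end{theorem}

\begin{theorem}[Global existence]\label{thm:global}
Assume \ref{A1}--\ref{A4}. For all $y_0\in\cY$ and $u_0\in L^2(\Omega;\R^3)$ there is a weak solution of~\eqref{eq:pde} on $[0,\infty)$.
\end{theorem}

\begin{remark}
The value $k=4$ is the smallest integer for which the energy bounds the curvature of the interface. This is also the threshold suggested by rigid bodies. For a tip of the form $z=|x|^{1+\alpha}$ in three dimensions, the drag coefficient is integrable in the distance when $\alpha<1$, see~\cite[Sect.~2]{GSST}. We make no claim for $k\leq3$ or for the second-grade energy of~\cite{BKS}.
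\end{remark}

\begin{remark}
In view of~\cite{HT10}, Theorem~\ref{thm:contact} has no analogue for rigid bodies in general containers. Our proof uses deformability in an essential way, since the test function is not a rigid motion.
\end{remark}

\section{Preliminary results}\label{sec:prelim}

From now on \ref{A1}--\ref{A4} are in force.

\subsection{Bounds from the energy}

For $E>0$ let $\cK=\{y\in\cY\mid\cE(y)\leq E\}$, and let $\overline\cK$ be its closure in $C^2(\overline S)$.

\begin{lemma}\label{lem:energy}
The set $\overline\cK$ is compact in $C^2(\overline S)$, and its elements satisfy $\|y\|_{H^k}\leq C$ and $\det\nabla y\geq1/C$. Given $T$ and $E_0$, there are $E,C,\alpha>0$ such that every solution as in Theorem~\ref{thm:contact} takes values in $\cK$ and satisfies
\[
\|u\|_{L^\infty L^2}+\|u\|_{L^2H^1}\leq C,\quad\|\partial_ty\|_{H^1}\leq C\|u\|_{H^1},\quad\|y(t)-y(t')\|_{C^2}\leq C|t-t'|^\alpha .
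\]
\end{lemma}

\begin{proof}
The $H^k$ bound follows from $y(S)\subset\Omega$ and the bound on $\nabla^ky$, and it gives compactness. For the determinant we argue as in~\cite{HK}. It is uniformly Lipschitz, so if it equals $\eps$ somewhere, then $\int_S(\det\nabla y)^{-3}\geq c\int_0^c(\eps+Cr)^{-3}r^2\,\mathrm dr$. The right-hand side diverges as $\eps\to0$.

The total mass is bounded, so \eqref{eq:energy} and Gronwall's lemma bound the energy and the dissipation. By lower semicontinuity, $\cE(y(t))\leq E$ for every $t$. Since $\dot C=2F^T(e(u)\circ y)F$, Korn's inequality in $H^1_0(\Omega)$ yields
\begin{equation}\label{eq:korn}
\mathcal D(y,u)\geq c\|e(u)\|^2_{L^2(\Omega)}\geq c\|u\|_{H^1(\Omega)}^2 .
\end{equation}
The remaining estimates follow by a change of variables and by interpolation between $H^1$ and $H^k$.
\end{proof}

\subsection{Transformation to a fixed domain}

Fix $\bar y\in\cY$ and put $\Omega_*=\Omega\setminus\bar y(\overline S)$. Stein's extension theorem~\cite[Ch.~VI]{Stein} and a cut-off give a linear operator $\sE$ with $(\sE w)\circ\bar y=w$. It is bounded from $H^j(S)$ to $H^j(\Omega)$ for $0\leq j\leq k$ and from $W^{1,\infty}(S)$ to $W^{1,\infty}(\Omega)$, and its values are supported in a fixed compact subset of $\Omega$. Let
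\[
\cU=\{y\in H^k(S;\R^3)\mid\|y-\bar y\|_{C^1}<\eps_0\},\qquad A_y=\mathrm{id}+\sE(y-\bar y).
\]
If $\eps_0$ is small, then $A_y$ is a uniformly bi-Lipschitz diffeomorphism of $\Omega$, and $y=A_y\circ\bar y$. In particular, $\cU\subset\cY$, and $\gap$ has a positive lower bound on $\cU$.

A field $\phi$ is solenoidal in the fluid if and only if $\psi=\phi\circ A_y$ satisfies
\[
\sD_y\psi:=(\cof\nabla A_y\cdot\nabla\psi)|_{\Omega_*}=0 .
\]
Each component $\Omega_i$ of $\Omega_*$ borders the solid, so there are $\psi_i\in C_c^\infty(\Omega)$ with $\int_{\Omega_j}\dv\psi_i=\delta_{ij}$. On each $\Omega_i$, Bogovski\u\i's operator is a bounded right inverse of $\dv$ from mean-free $L^r$ functions to $W^{1,r}_0$, $1<r<\infty$, see~\cite[Ch.~III]{Galdi}. Together they give a bounded right inverse $\sB\colon L^r(\Omega_*)\to W_0^{1,r}(\Omega)$ of $\sD_{\bar y}$ whose values on the solid lie in the span of the $\psi_i$. After decreasing $\eps_0$, we can define, for $r\in\{\frac32,2,6\}$,
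\[
\sB_y=\sB(\sD_y\sB)^{-1},\qquad\Pi_y=\mathrm{Id}-\sB_y\sD_y .
\]
Then $\Pi_y$ projects onto $\ker\sD_y$. It depends continuously on $y\in C^1$ as an operator on $H^1_0(\Omega)$ and on
\[
\cX=\{\psi\in W_0^{1,6}(\Omega)\mid\psi\circ\bar y\in H^k(S)\}.
\]
The identities $\Pi_{y'}-\Pi_y=-\sB_{y'}(\sD_{y'}-\sD_y)\Pi_y$ and $\sB_{y'}-\sB_y=-\sB_{y'}(\sD_{y'}-\sD_y)\sB_y$ show that
\begin{equation}\label{eq:lip}
\|\Pi_{y'}-\Pi_y\|_{W^{1,6}\to W^{1,3/2}}+\|\sB_{y'}-\sB_y\|_{L^6\to W^{1,3/2}}\leq C\|y'-y\|_{H^1}.
\end{equation}
Note that $W^{1,3/2}(\Omega)\subset L^2(\Omega)$.

Let $(y,u)$ satisfy (i) and (ii), with $y(t)\in\cU$. We set $A=A_{y(t)}$ and
\[
v=u\circ A,\qquad m=m_y=(\rho\circ A)\det\nabla A,\qquad b=m(\nabla A)^{-1}\big(v-\sE(v\circ\bar y)\big).
\]
On the solid, $m$ does not depend on $y$ and $b=0$. Since $\partial_tA=\sE(v\circ\bar y)$, Piola's identity and the chain rule give
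\begin{equation}\label{eq:ale}
\partial_tm+\dv b=0,\qquad\int_\Omega\rho u\cdot(\partial_t\phi+\nabla\phi\,u)=\int_\Omega v\cdot(m\,\partial_t\psi+\nabla\psi\,b).
\end{equation}

\begin{lemma}\label{lem:test}
\begin{enumerate}[label=(\alph*)]
\item Let $(y,u)$ satisfy (i) and (ii), with $y(t)\in\cU$. Suppose that \eqref{eq:weak} holds whenever $\phi\circ A=\Pi_y\psi_0$ with $\psi_0\in C^1_c([0,T);\cX)$. Then it holds for all test functions.
\item Let $(y,u)$ be a weak solution and let $\phi$ be admissible on an open interval $I\Subset(0,T)$. Let $\Gamma\in L^2(I;H^{-1}(\Omega))$ be such that
\begin{equation}\label{eq:Gamma}
\ddt\int_\Omega\rho w\cdot\phi=\int_\Omega\rho(\partial_tw+\nabla w\,u)\cdot\phi+\langle\Gamma,w\rangle
\end{equation}
for all $w\in C_c^\infty(\R\times\Omega;\R^3)$. Then $\ddt\int_\Omega\rho u\cdot\phi+\cS(\phi)=\langle\Gamma,u\rangle$. Both identities are meant in $\mathcal D'(I)$.
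\end{enumerate}
\end{lemma}

\begin{proof}
Let $f^\nu=\varrho_\nu*f$ denote mollification in time with an even kernel, after even reflection at $t=0$. Suppose $a\in H^1L^2$ is uniformly continuous with values in $L^\infty$, and $f\in L^\infty L^6$. Then the Friedrichs commutator $r_\nu=af^\nu-(af)^\nu$ tends to $0$ in $L^\infty L^6$. Its derivative
\[
\partial_tr_\nu=\partial_ta\,f^\nu+\int\varrho_\nu'(t-t')\big(a(t)-a(t')\big)f(t')\,\mathrm dt'
\]
is bounded in $L^2L^{3/2}$ and therefore tends weakly to $0$ there.

Let $\phi$ be admissible with compact time support, and $\psi=\phi\circ A$. Since $\sD_y\psi=0$, the function $\sD_y\psi^\nu$ is such a commutator. By~\eqref{eq:lip}, the difference $\Pi_y\psi^\nu-\psi^\nu=-\sB_y\sD_y\psi^\nu$ tends to $0$ in $L^\infty\cX$, and its time derivative tends weakly to $0$ in $L^2L^2$. Testing with $\Pi_y\psi^\nu$ gives
\begin{equation}\label{eq:moll}
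\int\cS(\phi)=\iint v\cdot\nabla\psi\,b+\lim_{\nu\to0}\Big(\iint mv\cdot\partial_t\psi^\nu+\int_\Omega m(0)(u_0\circ A_{y_0})\cdot\psi^\nu(0)\Big).
\end{equation}
If $\partial_t\psi\in L^2L^2$, this is~\eqref{eq:weak}, which proves (a).

For (b), replace $(\phi,\Gamma)$ by $(\vartheta\phi,\vartheta\Gamma+\vartheta'\rho\phi)$ with $\vartheta\in C_c^\infty(I)$. By a partition of unity we may assume that $y$ stays in one set $\cU$ near the support of $\vartheta$. We must show $\int\cS(\phi)=\int\langle\Gamma,u\rangle$. By density, the time integral of~\eqref{eq:Gamma} extends to $w\in L^2H_0^1$ with $\partial_tw\in L^1L^1$. We take $w=v^\nu\circ A^{-1}$, which converges to $u$ in $L^2H^1$, and obtain
\[
\iint v\cdot\partial_t(m\psi)^\nu=-\iint m\,\partial_tv^\nu\cdot\psi\longrightarrow\int\langle\Gamma,u\rangle+\iint\psi\cdot\nabla v\,b .
\]
By the commutator estimate, we may replace $(m\psi)^\nu$ by $m\psi^\nu$. Hence, by~\eqref{eq:ale},
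\[
\iint mv\cdot\partial_t\psi^\nu\to\int\langle\Gamma,u\rangle+\iint(\psi\cdot\nabla v\,b-\partial_tm\,v\cdot\psi)=\int\langle\Gamma,u\rangle-\iint v\cdot\nabla\psi\,b .
\]
Inserting this into~\eqref{eq:moll} proves (b).
\end{proof}

\subsection{Configurations close to contact}\label{sec:patch}

Let $y_*\in\overline\cK$. We call $a\in y_*(\overline S)$ a \emph{contact point} if $a\in\partial\Omega$ or if $a$ has more than one preimage. By Lemma~\ref{lem:energy}, there are $c,r_0>0$ with
\begin{equation}\label{eq:locinj}
|y(X)-y(X')|\geq c|X-X'|\qquad\text{for }y\in\overline\cK,\ |X-X'|\leq r_0 .
\end{equation}
Thus the set of contact points is compact. It is empty if and only if $y_*\in\cY$.

At a contact point, the image of a neighborhood of each preimage has a tangent cone, which is $\R^3$ or a half-space. The exterior of $\Omega$ contributes another half-space if $a\in\partial\Omega$. These cones have disjoint interiors. Otherwise two of the sets would share an interior point, and this would persist for nearby $y\in\cK$. So exactly two \emph{sheets} meet at $a$, and their cones are opposite half-spaces.

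We choose Cartesian coordinates $(x,z)\in\R^2\times\R$ centered at $a$ such that the sheet $\sigma\in\{+,-\}$ has the cone $\{\sigma z\geq0\}$. The sheet $+$ is solid, and the sheet $-$ is either solid or the wall. For each solid sheet, we fix a smooth boundary chart $\Phi_\sigma(X',\zeta)$ of $\overline S$, $\zeta\geq0$, centered at the corresponding preimage of $a$. By a linear change of variables we arrange that $\nabla(y_*\circ\Phi_\sigma)(0)=\operatorname{diag}(1,1,\sigma1)$.

Let $\delta>0$ be small. It will be fixed in the proof of Lemma~\ref{lem:solid}, depending only on these charts. We then choose $r\in(0,1)$ small, and finally a small relatively open $C^2$-neighborhood $\cO$ of $y_*$ in $\overline\cK$. For $y\in\cO$, the inverse function theorem gives functions $Z_\sigma,f_\sigma$ on $D=B_{5r}\times[0,r)$ with
\[
\Theta_\sigma(x,\zeta):=\Phi_\sigma(Z_\sigma(x,\zeta),\zeta),\qquad y\circ\Theta_\sigma=(x,f_\sigma).
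\]
For the wall we set $Z_-=x$ and let $z=f_-(x)$ be its graph. All these functions are bounded in $H^k(D)$, and we may assume
\begin{equation}\label{eq:small}
|\nabla(Z_\sigma-x)|+|\nabla_xf_\sigma|\leq\delta,\qquad|Z_\sigma-x|\leq r/4,\qquad|f_\sigma(\cdot,0)|\leq r/4 .
\end{equation}
If $y\in\cO\cap\cK$, the fluid in $B_{5r}\times(-r/2,r/2)$ is the region between the graphs of $f_\pm(\cdot,0)$, and $h=(f_+-f_-)(\cdot,0)$ is positive. We denote the part of this region over $B_{4r}$ by $G$. Since $h\geq0$ on $B_{5r}$ and $\|h\|_{C^2}\leq C$, Taylor's formula in the direction $-\nabla h$ gives Glaeser's inequality
\begin{equation}\label{eq:glaeser}
|\nabla h|^2\leq Ch\qquad\text{on }B_{4r}.
\end{equation}

Fix $\chi\in C_c^\infty(B_{3r/2})$ with $\chi=1$ on $B_r$. At $\zeta=0$ we define
\[
\kappa_\sigma=\chi(Z_\sigma)^2\det\nabla_xZ_\sigma,\qquad\kappa=\kappa_+\kappa_-,\qquad\cG_a(y)=\int_{B_{4r}}\frac\kappa h\,\mathrm dx .
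\]
The weights $\kappa_\sigma$ are bounded in $C^1$ and supported in $B_{2r}$. The global counterpart of $\cG_a$ is
\[
\cH(y)=\int_{\partial S}\mathfrak d_y^{-1}.
\]

\begin{lemma}\label{lem:cover}
For each $y_*\in\overline\cK$ there are finitely many contact points $a$ (possibly none) and a neighborhood $\cO$ such that, for $y\in\cO\cap\cK$ and each of these points,
\begin{equation}\label{eq:compare}
\int_{B_{4r}}h^{-1}\leq C\cH(y),\qquad\cH(y)\leq C\Big(1+\sum_a\cG_a(y)\Big).
\end{equation}
Moreover, if $y_n\in\cK$ converge to $y_*$ in $C^2$ and $\cH(y_n)$ is bounded, then $y_*\in\cY$.
\end{lemma}

\begin{proof}
For a solid sheet and $x\in B_{4r}$ we have $ch(x)\leq\mathfrak d_y(\Theta_\sigma(x,0))\leq Ch(x)$. Indeed, points of the same sheet are covered by~\eqref{eq:locinj}. The distance to the opposite graph is comparable to $h(x)$ by~\eqref{eq:small}, and all other points stay at a fixed distance. This gives the first inequality.

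Finitely many of the sets $\Phi_\sigma(B_{r/2}\times\{0\})$ cover the preimage of the contact set. At the corresponding points $x$ we have $\kappa\geq\frac12$ by~\eqref{eq:small}. On the rest of $\partial S$, compactness gives $\mathfrak d_y\geq c$ for $y$ close to $y_*$. This proves the second inequality.

If $y_*$ has a contact point, then its gap function there satisfies $0\leq h_*(x)\leq C|x|^2$. Hence $\int_{B_{4r}}h_*^{-1}=\infty$, and Fatou's lemma shows that $\cH(y_n)\to\infty$.
\end{proof}

\section{The time-discretized system}\label{sec:discrete}

\begin{proposition}[Local existence]\label{prop:local}
Let $\bar y\in\cY$ and $R>0$. There is $T_0>0$ such that a weak solution exists on $[0,T_0)$ whenever $\|y_0-\bar y\|_{C^1}<\eps_0/2$ and $\|y_0\|_{H^k}+\|u_0\|_{L^2}\leq R$. The time $T_0$ depends on $g$ only through $\|g\|_\infty$.
\end{proposition}

\begin{proof}
\emph{Step 1: The scheme.} Let $\tau>0$, $y^0=y_0$ and $v^0=u_0\circ A_{y_0}$. Given $y^{j-1}\in\cU$, set $m_j=m_{y^{j-1}}$, with $m_0=m_1$. Let $b_1=0$, and for $j\geq2$ let $b_j$ be the field $b$ formed with $y^{j-1}$ and $v^{j-1}$. We seek $v^j$ in
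\[
\mathcal V_j=\{\psi\in H^1_0(\Omega)\mid\psi\circ\bar y\in H^k(S),\ \sD_{y^{j-1}}\psi=0\}
\]
such that, with $y^j=y^{j-1}+\tau v^j\circ\bar y$ and for all $\psi\in\mathcal V_j$,
\begin{equation}\label{eq:scheme}
\int_\Omega\frac{\sqrt{m_j}v^j-\sqrt{m_{j-1}}v^{j-1}}\tau\cdot\sqrt{m_j}\psi+\frac12\int_\Omega(\psi\cdot\nabla v^jb_j-v^j\cdot\nabla\psi\,b_j)+\cS_j(\psi)=0 .
\end{equation}
Here $\cS_j$ is $\cS$ at time $j\tau$ for the deformation $y^{j-1}$, with $v^j$ and $\psi$ transported by $A_{y^{j-1}}$, except that $\nabla^ky$ is evaluated at $y^j$. The form of the inertia term goes back to~\cite{GQ}. The problem is linear in $v^j$, and $b_j\in L^6$. It is coercive on $\mathcal V_j$ by~\eqref{eq:korn} and the term $\tau\lambda\|\nabla^k(v^j\circ\bar y)\|_{L^2}^2$. The Lax--Milgram lemma yields $v^j$.

\emph{Step 2: Bounds.} Let $E^j=\frac12\int_\Omega m_j|v^j|^2+\frac\lambda2\|\nabla^ky^j\|^2_{L^2}$, and let $\mathcal D_j\geq c\|v^j\|_{H^1}^2$ be the dissipation in step $j$. Taking $\psi=v^j$ gives
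\begin{equation}\label{eq:discenergy}
E^j-E^{j-1}+\tau\mathcal D_j\leq-\tau\int_S\partial_FW(\nabla y^{j-1})\cdot\nabla(v^j\circ\bar y)+\tau\int_\Omega m_j(g\circ A_{y^{j-1}})\cdot v^j .
\end{equation}
The right-hand side is at most $C\tau\|v^j\|_{H^1}$. As long as the previous iterates lie in $\cU$ and $j\tau\leq1$, we obtain
\[
\|v^j\|_{L^2}+\|y^j\|_{H^k}+\sum_{i=1}^j\tau\|v^i\|_{H^1}^2\leq C,\qquad\|y^j-y_0\|_{H^1}\leq C(j\tau)^{1/2}.
\]
By interpolation and induction, $\|y^j-\bar y\|_{C^1}\leq\frac34\eps_0$ for $j\tau\leq T_0$, with $T_0$ as claimed. Along a subsequence $\tau\to0$, the interpolants of $y^j$ converge to some $y$ in $L^\infty C^2$ and weakly-$*$ in $L^\infty H^k$. The piecewise constant interpolants $v_\tau$ converge to some $v$ weakly in $L^2H^1_0$ and weakly-$*$ in $L^\infty L^2$. Moreover, $\partial_ty=v\circ\bar y$ and $\sD_yv=0$.

\emph{Step 3: Strong convergence.} For $\psi_0\in\cX$ put $\psi^j=\Pi_{y^{j-1}}\psi_0$. By~\eqref{eq:lip},
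\begin{equation}\label{eq:dq}
\|\sqrt{m_j}\psi^j-\sqrt{m_{j-1}}\psi^{j-1}\|_{L^2}\leq C\tau\|v^{j-1}\|_{H^1}\qquad(j\geq2).
\end{equation}
Since $\|b_j\|_{L^2}\leq C$, equation~\eqref{eq:scheme} shows that the increments of $\int_\Omega m_jv^j\cdot\psi^j$ are bounded by $C\tau(1+\|v^j\|_{H^1}+\|v^{j-1}\|_{H^1})$. With the obvious notation for interpolants, the functions $t\mapsto\int_\Omega m_\tau v_\tau\cdot\Pi_\tau\psi_0$ thus have bounded variation, and they converge strongly in $L^2(0,T_0)$.

Let $P_n$ be the projection onto the first $n$ elements of an orthonormal basis of $H_0^1$ consisting of $C_c^\infty$ functions. The operators $\Pi_\tau(t)\colon H^1_0\to L^2$ are compact and lie in a norm-compact set. Hence $\|\Pi_\tau(\mathrm{Id}-P_n)\|_{H_0^1\to L^2}\to0$ as $n\to\infty$, uniformly in $t$ and $\tau$. As $v_\tau=\Pi_\tau v_\tau$, we conclude that
\[
\lim_{\tau\to0}\iint m_\tau|v_\tau|^2=\lim_{n\to\infty}\lim_{\tau\to0}\iint m_\tau v_\tau\cdot\Pi_\tau P_nv_\tau=\lim_{n\to\infty}\iint mv\cdot\Pi_yP_nv=\iint m|v|^2 .
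\]
Therefore $v_\tau\to v$ in $L^2L^3$ and $b_\tau\to b$ in $L^2L^2$.

\emph{Step 4: The limit.} For $\psi_0\in C_c^1([0,T_0);\cX)$, test~\eqref{eq:scheme} with $\tau\Pi_{y^{j-1}}\psi_0(j\tau)$ and sum by parts. The functions $\Pi_{y^{j-1}}\psi_0(j\tau)$ converge to $\psi=\Pi_y\psi_0$ in $L^\infty\cX$. As in~\eqref{eq:dq}, the difference quotients of their products with $\sqrt{m_j}$ converge weakly in $L^2L^2$. With $u=v\circ A^{-1}$ and $\phi=\psi\circ A^{-1}$, we obtain
\[
-\iint\sqrt m\,v\cdot\partial_t(\sqrt m\,\psi)+\frac12\iint(\psi\cdot\nabla v\,b-v\cdot\nabla\psi\,b)+\int\cS(\phi)=\int_\Omega m(0)v^0\cdot\psi(0).
\]
By~\eqref{eq:ale} this is~\eqref{eq:weak}, and Lemma~\ref{lem:test}(a) extends it to all test functions. Finally, we sum~\eqref{eq:discenergy} and use lower semicontinuity together with $\int_S\partial_FW(\nabla y)\cdot\nabla\partial_ty=\ddt\int_SW(\nabla y)$. This gives~\eqref{eq:energy}.
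\end{proof}

\section{Estimate of the gap}\label{sec:gap}

In this section, $(y,u)$ is a solution as in Theorem~\ref{thm:contact}, and $\cO$ is a neighborhood from Lemma~\ref{lem:cover}. We assume $y(t)\in\cO$ on a compact interval $I=[t_1,t_2]$, and we fix one of the contact points $a$. The function $h$ has a positive lower bound on $I\times B_{4r}$, which justifies the computations. \emph{The constants $C$ do not depend on this lower bound or on $I$.} We write $\Upsilon(t)=1+\|u(t)\|_{H^1(\Omega)}$ and extend functions in $H_0^1(\Omega)$ by zero.

Let $U_\sigma=u(t,x,f_\sigma)$, so that $U_-=0$ for the wall. Differentiating $y\circ\Theta_\sigma=(x,f_\sigma)$ gives
\begin{equation}\label{eq:kin}
\partial_tZ_\sigma=-\nabla_xZ_\sigma\,U_\sigma',\qquad\partial_tf_\sigma=U_{\sigma,3}-U_\sigma'\cdot\nabla_xf_\sigma .
\end{equation}
Both derivatives are bounded by $C\Upsilon$ in $H^1(D)$. We also put
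\[
N=(-\nabla_xf_-,1),\qquad M=|N|^2(\mathrm{Id}+\nabla_xf_-\otimes\nabla_xf_-).
\]

\subsection{The test function in the fluid}

In this subsection, functions on $D$ are evaluated at $\zeta=0$, and $q=\kappa M^{-1}\nabla h$. By~\eqref{eq:glaeser}, $|q|\leq C\sqrt h$ and $|\nabla q|\leq C$.

\begin{lemma}\label{lem:fluid}
Let $Q_\pm,K_\pm\colon I\times\R^2\to\R^2$ be supported in $I\times\overline B_{3r}$ and satisfy
\begin{gather}
\|Q_\sigma\|_{H^{5/2}}+\|K_\sigma\|_{H^{3/2}}\leq C,\qquad\|\partial_tQ_\sigma\|_{H^{-1/2}}+\|\partial_tK_\sigma\|_{H^{-3/2}}\leq C\Upsilon,\label{eq:QK}\\
|Q_+-Q_--q|\leq h\quad\text{on }B_{4r}.\label{eq:flux}
\end{gather}
Then there is a solenoidal field $\phi\in L^\infty W^{1,6}(G)$ that vanishes for $|x|>7r/2$ and has the traces
\begin{equation}\label{eq:trace}
\phi=(K_\sigma,\ K_\sigma\cdot\nabla f_\sigma-\dv Q_\sigma)\qquad\text{at }z=f_\sigma .
\end{equation}
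It satisfies $\|\phi\|_{L^2(G)}\leq C$ and
\begin{equation}\label{eq:visc}
\Big|\int_Ge(u)\cdot e(\phi)-3\ddt\cG_a\Big|\leq C\Upsilon(1+\cH)^{1/2}.
\end{equation}
Moreover, there is $\Gamma_f$ with $\|\Gamma_f\|_{H^{-1}(\Omega)}\leq C\Upsilon(1+\cH)^{1/2}$ such that, for $w\in C_c^\infty(\R\times\Omega;\R^3)$,
\begin{equation}\label{eq:Gammaf}
\ddt\int_Gw\cdot\phi=\int_G(\partial_tw+\nabla w\,u)\cdot\phi+\langle\Gamma_f,w\rangle .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: Construction.} Let $\varrho\in C_c^\infty(B_1)$ be even with integral $1$, and set
\[
L_\sigma(x,\ell)=\int_{\R^2}(Q_\sigma+\ell K_\sigma)(x+\ell\tilde x)\,\varrho(\tilde x)\,\mathrm d\tilde x,\qquad|\ell|<1 .
\]
Then $L_\sigma=Q_\sigma$ and $\partial_\ell L_\sigma=K_\sigma$ at $\ell=0$. The Fourier transform in $x$ is $\hat\varrho(\ell\,\cdot)(\hat Q_\sigma+\ell\hat K_\sigma)$. Plancherel's theorem shows that this operator maps $H^{j-1/2}\times H^{j-3/2}$ to $H^j(\R^2\times(-1,1))$ for $j=0$ and $j=3$. Hence $L_\sigma$ is bounded in $H^3\subset C^1\cap W^{2,6}$, and $\|\partial_tL_\sigma\|_{L^2}\leq C\Upsilon$. On $G$ we define
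\begin{gather*}
s=\frac{z-f_-}h,\qquad\theta(s)=3s^2-2s^3,\qquad\Psi_\sigma(x,z)=L_\sigma(x,z-f_\sigma(x)),\\
\Psi=\Psi_-+\theta(s)(\Psi_+-\Psi_-),\qquad\phi=(\partial_z\Psi,-\dv_x\Psi).
\end{gather*}
This field is solenoidal, and $h\leq r/2$ gives the claim on its support. Since $\theta'(0)=\theta'(1)=0$, we obtain~\eqref{eq:trace}.

By~\eqref{eq:flux} and the $C^1$ bound, $\Psi_+-\Psi_-=q+O(h)$ and $\nabla(\Psi_+-\Psi_-)=O(1)$. By~\eqref{eq:glaeser}, $\nabla s=h^{-1}N+O(h^{-1/2})$ and $\nabla^2s=O(h^{-3/2})$. It follows that $|\phi|\leq Ch^{-1/2}$, so that $\|\phi\|_{L^2(G)}\leq C$. It also follows that
\begin{equation}\label{eq:expansion}
\nabla\phi=\frac{\theta''(s)}{h^2}\,\mathsf t\otimes N+R,\qquad\mathsf t=(q,q\cdot\nabla f_-),\qquad|R|\leq C\Big(\frac1h+|\nabla^2\Psi_+|+|\nabla^2\Psi_-|\Big).
\end{equation}
We have $\int_Gh^{-2}=\int_{B_{4r}}h^{-1}\leq C\cH$, and hence $\|R\|_{L^2(G)}\leq C(1+\cH)^{1/2}$.

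\emph{Step 2: The viscous term.} Write $\simeq$ for equality up to terms bounded by $C\Upsilon(1+\cH)^{1/2}$. In particular, $\int_Gh^{-1}|\nabla u|\simeq0$. With the tangential derivatives $\bar\partial_i=\partial_i+\partial_if_-\,\partial_z$, $i=1,2$, we have
\[
\nabla=(\bar\partial_1,\bar\partial_2,0)+N\partial_z,\qquad N\cdot\partial_zu=-\bar\partial_1u_1-\bar\partial_2u_2 ,
\]
the second identity being $\dv u=0$. Moreover, $\mathsf t\cdot N=0$ and $\mathsf t=(|N|^{-2}Mq,0)+(q\cdot\nabla f_-)N$. Therefore
\[
\nabla u\cdot(\mathsf t\otimes N+N\otimes\mathsf t)=\kappa\nabla h\cdot\partial_zu'+\sum_{i=1}^2c_i\cdot\bar\partial_iu .
\]
The coefficients $c_i(x)$ are linear in $q$. They have compact support and satisfy $|c_i|\leq C\sqrt h$ and $|\nabla c_i|\leq C$.

Let $\tilde u(x,s)=u(x,f_-+sh)$, so that $\bar\partial_iu=\partial_i\tilde u-s\,\partial_ih\,\partial_zu$. We use~\eqref{eq:glaeser} and integrate by parts, once in $x_i$ and once in $s$, to find
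\[
\int_G\frac{\theta''}{h^2}c_i\cdot\bar\partial_iu\simeq\int_{B_{4r}}\!\int_0^1\theta''\,\frac{c_i}h\cdot\partial_i\tilde u\,\mathrm ds\,\mathrm dx=\int_{B_{4r}}\!\int_0^1\theta'\,\partial_i\Big(\frac{c_i}h\Big)\cdot\partial_s\tilde u\,\mathrm ds\,\mathrm dx\simeq0 .
\]
The last step holds because $|\nabla(c_i/h)|\leq C/h$ and $\partial_s\tilde u\,\mathrm ds=\partial_zu\,\mathrm dz$. Put $\bar u=\int_0^1\tilde u\,\mathrm ds$. Since $\theta''=6-12s$, we have $\int_0^1\theta''\partial_s\tilde u\,\mathrm ds=6(2\bar u-U_+-U_-)$. Thus~\eqref{eq:expansion} yields
\begin{equation}\label{eq:lub}
\int_Ge(u)\cdot e(\phi)\simeq3\int_{B_{4r}}\frac\kappa{h^2}\nabla h\cdot(2\bar u'-U_+'-U_-').
\end{equation}

\emph{Step 3: The derivative of $\cG_a$.} The function $\kappa_\sigma$ is the density of the image of the fixed measure $\chi^2\,\mathrm dX'$ under the horizontal motion of the sheet. This fact, together with $\dv u=0$ and~\eqref{eq:kin}, gives
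\[
\partial_t\kappa_\sigma+\dv(\kappa_\sigma U_\sigma')=0,\qquad\partial_th+\dv(h\bar u')=0 .
\]
The factors $\kappa_\pm$ and $1/h$ belong to $L^\infty C^1\cap H^1H^{-1}$. So $\cG_a$ is absolutely continuous on $I$, and mollification in time justifies the product rule:
\begin{align*}
\ddt\cG_a&=\int\kappa_+U_+'\cdot\nabla\frac{\kappa_-}h+\kappa_-U_-'\cdot\nabla\frac{\kappa_+}h-h\bar u'\cdot\nabla\frac\kappa{h^2}\\
&=\int\frac\kappa{h^2}\nabla h\cdot(2\bar u'-U_+'-U_-')+\int\frac{\kappa_+(U_+'-\bar u')\cdot\nabla\kappa_-+\kappa_-(U_-'-\bar u')\cdot\nabla\kappa_+}h .
\end{align*}
The last integral is $\simeq0$, since $|U_\sigma-\bar u|\leq\int_{f_-}^{f_+}|\partial_zu|\,\mathrm dz$. Comparison with~\eqref{eq:lub} proves~\eqref{eq:visc}.

\emph{Step 4: Inertia.} We define
\begin{multline*}
\langle\Gamma_f,w\rangle=\int_Gw\cdot\nabla\phi\,u-\int_G(\partial_zw'-\nabla_xw_3)\cdot\partial_t\Psi\\
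+\sum_{\sigma=\pm}\sigma\big\langle\partial_tQ_\sigma-K_\sigma\partial_tf_\sigma,\ (w'+w_3\nabla f_\sigma)|_{z=f_\sigma}\big\rangle .
\end{multline*}
If $f_\sigma,Q_\sigma,K_\sigma$ are smooth in time, the last two terms equal $\int_Gw\cdot\partial_t\phi$, by integration by parts. By the transport theorem, they then also equal
\[
\ddt\int_Gw\cdot\phi-\int_G\partial_tw\cdot\phi-\sum_\sigma\sigma\int(w\cdot\phi)|_{z=f_\sigma}\,\partial_tf_\sigma .
\]
This identity extends to the general case by mollifying $f_\sigma,Q_\sigma,K_\sigma$ in time, using~\eqref{eq:QK} and Step~1. By~\eqref{eq:kin} and $\dv u=0$, the last sum equals $\int_Gu\cdot\nabla(w\cdot\phi)$. This proves~\eqref{eq:Gammaf}.

It remains to estimate $\Gamma_f$. Traces of $H^1$ functions on the uniformly Lipschitz graphs $z=f_-+sh$ are bounded in $H^{1/2}\subset L^4$. Hence
\[
\int_Gh^{-3/2}|u||w|=\int_0^1\!\!\int_{B_{4r}}h^{-1/2}|\tilde u||\tilde w|\,\mathrm dx\,\mathrm ds\leq C\cH^{1/2}\|u\|_{H^1}\|w\|_{H^1}.
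\]
Together with~\eqref{eq:expansion} and $H^1(\Omega)\subset L^4(\Omega)$, this controls the first term. For the second, note that $|\partial_ts|\leq(|\partial_tf_+|+|\partial_tf_-|)/h$ and $|\Psi_+-\Psi_-|\leq C\sqrt h$. So
\[
\|\partial_t\Psi\|_{L^2(G)}\leq C\sum_\sigma\big(\|\partial_tL_\sigma\|_{L^2}+\|\partial_tf_\sigma\|_{L^2(B_{4r})}\big)\leq C\Upsilon .
\]
The third term is at most $C\Upsilon\|w\|_{H^1}$ by~\eqref{eq:QK} and the trace theorem.
\end{proof}

\subsection{The test function in the solid}

\begin{lemma}\label{lem:solid}
There are $Q_\pm,K_\pm$ as in Lemma~\ref{lem:fluid}, with $Q_-=K_-=0$ in the case of the wall, and a field $\xi\in L^\infty H^k(S)\cap H^1L^2(S)$ with the following properties. The field $\xi$ vanishes outside the sets $\Theta_\sigma(\overline B_{3r}\times[0,r/2])$. On each solid sheet, $\xi(\Theta_\sigma(x,0))$ equals the right-hand side of~\eqref{eq:trace}. Finally,
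\begin{equation}\label{eq:solid}
\|\xi\|_{H^2(S)}\leq C,\qquad\|\partial_t\xi\|_{H^1(S)^*}\leq C\Upsilon,\qquad\int_S\nabla^ky\cdot\nabla^k\xi\geq-C .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: A parabolic operator.} Let $p$ be the collection of the vectors $p_\sigma=(-Z_\sigma,f_\sigma)$ over the solid sheets. Put $f_w=f_-$ in the case of the wall and $f_w=0$ otherwise. Choose $\eta\in C_c^\infty([0,r/2))$ with $\eta(0)=1$, and define on $D$
\begin{gather*}
\omega=\eta(\zeta)\chi(Z_+)\chi(Z_-),\qquad Q^0_\sigma=\omega^2\det\nabla_xZ_+\det\nabla_xZ_-\;M^{-1}\nabla_x(f_\sigma-f_w),\\
\cN_\sigma(p)=\big(\omega^2\Delta_xZ_\sigma,\ \omega^2\Delta_xZ_\sigma\cdot\nabla_xf_\sigma-\dv_xQ^0_\sigma\big).
\end{gather*}
At $\zeta=0$ we have $Q_+^0-Q_-^0=q$. Expanding the divergence and using~\eqref{eq:small}, we find
\begin{equation}\label{eq:N}
\cN(p)=-\omega^2(\delta^{il}+E^{il})\,\partial_i\partial_lp+\omega\,\mathsf r,\qquad|E^{il}|\leq C_0\delta .
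\end{equation}
Here $i,l\in\{1,2\}$ are summed, $E^{il}$ and $\mathsf r$ are smooth functions of $(x,\zeta,p,\nabla_xp)$, and $C_0$ is an absolute constant. Indeed, a second derivative of $p$ that arises from $M^{-1}$ or from the determinants is multiplied by $\nabla_x(f_\sigma-f_w)=O(\delta)$.

Since $\cN(p)$ lies only in $H^{k-2}$, we regularize it as in the theory of quasilinear parabolic systems~\cite[Ch.~15]{Taylor}. Let $J_\eps$, $\eps<r$, be mollification in $x$ with a nonnegative even kernel, and set
\[
p_\eps=J_\eps p,\qquad\Xi^\eps=J_\eps\,\cN(p_\eps).
\]
The function $p_\eps$ satisfies~\eqref{eq:small} over $B_{4r}$. So the corresponding cut-off $\omega_\eps$ is supported over $B_{2r}$, and $\Xi^\eps$ over $B_{3r}$. For fixed $\eps$ we have $\Xi^\eps\in L^\infty H^k(D)\cap H^1L^2(D)$.

Uniformly in $\eps$, the field $\Xi^\eps$ is bounded in $H^2(D)$. It converges uniformly to $\cN(p)$ as $\eps\to0$, because $p$ is bounded in $C^{2,1/2}$. Furthermore,
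\[
\partial_t\Xi^\eps=J_\eps\big(a_2\nabla_x^2\partial_tp_\eps+a_1\nabla_x\partial_tp_\eps+a_0\partial_tp_\eps\big),
\]
where the coefficients are supported over $B_{2r}$, $a_2$ is bounded in $H^3(D)$, and $a_1,a_0$ are bounded in $H^2(D)$. The space $H^{3/2}(\R^2)$ is an algebra, so its elements are multipliers on $H^j(\R^2)$ for $|j|\leq\frac32$. With~\eqref{eq:kin} we conclude that
\begin{equation}\label{eq:dtXi}
\|\partial_t\Xi^\eps\|_{L^2(0,r;H^{-1}(\R^2))}+\|\partial_t\Xi^\eps(\cdot,0)\|_{H^{-3/2}}+\|\partial_tQ^0_\sigma(\cdot,0)\|_{H^{-1/2}}\leq C\Upsilon .
\end{equation}
Also, $Q^0_\sigma(\cdot,0)$ is bounded in $H^{5/2}$.

\emph{Step 2: Correction of the flux.} At $\zeta=0$ let
\[
\varphi_\sigma=\Xi^\eps_\sigma\cdot(-\nabla_xf_\sigma,1)+\dv_xQ_\sigma^0,\qquad\gamma_\sigma(t)=\int_{\R^2}\varphi_\sigma .
\]
Then $\varphi_\sigma$ is bounded in $H^{3/2}$, it tends to $0$ uniformly as $\eps\to0$, and $\|\partial_t\varphi_\sigma\|_{H^{-3/2}}\leq C\Upsilon$. Fix $\beta\in C_c^\infty(B_r)$ with integral $1$. By Costabel and McIntosh~\cite[Sect.~3]{CM}, the associated Bogovski\u\i\ operator $\mathcal B$ has the following property for every $j\in\R$. It maps distributions in $H^j(\R^2)$ supported in $\overline B_{3r}$ boundedly to fields in $H^{j+1}(\R^2)$ supported in $\overline B_{3r}$, and $\dv\mathcal B\varphi=\varphi-\beta\int\varphi$. On the solid sheets we set
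\[
\Xi_\sigma=\Xi^\eps_\sigma-(0,0,\gamma_\sigma\beta\eta),\qquad Q_\sigma=Q_\sigma^0(\cdot,0)-\mathcal B\varphi_\sigma,\qquad K_\sigma=\Xi_\sigma'(\cdot,0).
\]
We define $\xi$ by $\xi\circ\Theta_\sigma=\Xi_\sigma$, and by zero elsewhere.

By construction, $\Xi_\sigma(\cdot,0)$ is the right-hand side of~\eqref{eq:trace}, and \eqref{eq:QK} holds uniformly in $\eps$. By interpolation, $\mathcal B\varphi_\sigma\to0$ uniformly on $I\times\R^2$. We now fix $\eps$, depending on $I$, so small that \eqref{eq:flux} holds. The first bound in~\eqref{eq:solid} is clear. The second follows from~\eqref{eq:dtXi} and $(\partial_t\xi)\circ\Theta_\sigma=\partial_t\Xi_\sigma+\nabla_x\Xi_\sigma U_\sigma'$.

\emph{Step 3: Products of derivatives.} Consider a product of derivatives, of orders $o_i\geq2$, of functions that are bounded in $H^k(D)$. Call $\sum(o_i-1)$ its weight. We claim:
\begin{itemize}
\item[($*$)] If all $o_i\leq k$ and the weight is at most $k+1$, then the product is bounded in $L^2$, except possibly for the pair of orders $(k,3)$.
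\end{itemize}
Derivatives of order at most $k-2$ are bounded, and those of order $k-1$ lie in $L^6$. Since $k\geq4$, at most two factors have order $k-1$. A factor of order $k$ leaves weight at most $2$ for the others. This proves~($*$).

Let $\Lambda=\|\omega_\eps\nabla_x\nabla^kp_\eps\|_{L^2(D)}$, and apply $\nabla^k$ to~\eqref{eq:N} at $p_\eps$. All terms have weight at most $k+1$. A derivative of order $k+2$ occurs only in the principal term. Every derivative of order $k+1$ has the form $\nabla_x\nabla^kp_\eps$ and is multiplied by $\omega_\eps$ and a bounded function. The pairs $(k,3)$ occur only when no derivative falls on $\omega_\eps^2$. For them, $H^1(\R^2)\subset L^4(\R^2)$ and the trace theorem give
\[
\big\|\omega_\eps|\nabla^kp_\eps||\nabla^3p_\eps|\big\|_{L^2}\leq\|\omega_\eps\nabla^kp_\eps\|_{L^2_\zeta L^4_x}\|\nabla^3p_\eps\|_{L^\infty_\zeta L^4_x}\leq C(1+\Lambda).
\]
The other terms are covered by~($*$). Lower derivatives of $\cN(p_\eps)$ are treated in the same way. Hence
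\begin{equation}\label{eq:DkN}
\begin{gathered}
\nabla^k\cN(p_\eps)=-\partial_i\big(\omega_\eps^2(\delta^{il}+E^{il})\,\partial_l\nabla^kp_\eps\big)+R_\eps,\\
\|R_\eps\|_{L^2}+\|\Xi\|_{H^{k-1}}\leq C(1+\Lambda).
\end{gathered}
\end{equation}

\emph{Step 4: The G\aa rding inequality.} Denote by $[\nabla\Theta_\sigma]^k$ the action of $\nabla\Theta_\sigma$ on all $k$ derivative indices. Differentiating $y\circ\Theta_\sigma=(x,f_\sigma)$ and $\xi\circ\Theta_\sigma=\Xi_\sigma$ $k$ times gives
\begin{align*}
(\nabla^ky\circ\Theta_\sigma)[\nabla\Theta_\sigma]^k&=(0,\nabla^kf_\sigma)-\nabla_{X'}(y\circ\Phi_\sigma)\nabla^kZ_\sigma+R'=(\mathrm{Id}+O(\delta))\nabla^kp_\sigma+R',\\
(\nabla^k\xi\circ\Theta_\sigma)[\nabla\Theta_\sigma]^k&=\nabla^k\Xi_\sigma+R''.
\end{align*}
Here we used that $\nabla_{X'}(y\circ\Phi_\sigma)=\nabla_x(x,f_\sigma)(\nabla_xZ_\sigma)^{-1}$ differs from $\nabla_x(x,0)$ by $O(\delta)$. The terms in $R'$ have orders at most $k-1$ and weight at most $k-1$, so $\|R'\|_{H^1}\leq C$ by~($*$). The terms in $R''$ are products of $\nabla^j\xi$, $1\leq j\leq k-1$, with derivatives of $\Theta_\sigma$ of weight $k-j$. Distinguishing $j=k-1$, $j=k-2$ and $j\leq k-3$, Sobolev's embedding gives $\|R''\|_{L^2}\leq C\|\Xi\|_{H^{k-1}}$.

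The correction $\gamma_\sigma\beta\eta$ is bounded in $H^k$. A change of variables therefore yields
\[
\int_S\nabla^ky\cdot\nabla^k\xi\geq\int_D(\mathbb A\nabla^kp+R)\cdot\nabla^k\Xi^\eps-C(1+\Lambda),\qquad\|\mathbb A\|_{C^1}+\|R\|_{H^1}\leq C .
\]
Up to a relative error $O(\delta)$, the tensor $\mathbb A$ is the Euclidean scalar product of $k$-th derivatives, written in the coordinates $\Theta_\sigma$. Thus, for small $\delta$, we have $|\mathbb A|\leq C_1$ and $\mathbb AP\cdot P\geq c_1|P|^2$ for all $P$. The constants $c_1,C_1>0$ depend only on the charts $\Phi_\sigma$, and not on $\delta$ or $r$.

We move $J_\eps$ to the first factor, insert~\eqref{eq:DkN}, and integrate by parts in $x_i$. No boundary terms appear, since these directions are tangential. By Friedrichs' commutator lemma,
\[
\big\|\partial_iJ_\eps(\mathbb A\nabla^kp+R)-\mathbb A\,\partial_i\nabla^kp_\eps\big\|_{L^2(B_{2r}\times(0,r))}\leq C\big(\|\mathbb A\|_{C^1}\|\nabla^kp\|_{L^2}+\|R\|_{H^1}\big)\leq C .
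\]
Consequently,
\begin{align*}
\int_S\nabla^ky\cdot\nabla^k\xi&\geq\int_D\omega_\eps^2\,\mathbb A\,\partial_i\nabla^kp_\eps\cdot(\delta^{il}+E^{il})\,\partial_l\nabla^kp_\eps-C(1+\Lambda)\\
&\geq(c_1-2C_0C_1\delta)\Lambda^2-C(1+\Lambda).
\end{align*}
We fix $\delta$ so small that $4C_0C_1\delta\leq c_1$. The right-hand side is then bounded from below independently of $\eps$.
\end{proof}

\subsection{The integral bound}

\begin{proposition}\label{prop:gap}
If $y(t)\in\cO$ for all $t\in[t_1,t_2]$, then $\cH(y(t))\leq C\big(1+\cH(y(t_1))\big)$ on this interval.
\end{proposition}

\begin{proof}
Fix a contact point $a$ from Lemma~\ref{lem:cover}, and take $\xi,Q_\pm,K_\pm$ from Lemma~\ref{lem:solid}. Let $\phi$ be $\xi\circ y^{-1}$ in the solid, the field from Lemma~\ref{lem:fluid} in $G$, and zero elsewhere. The traces match, so $\phi$ is admissible. By~\eqref{eq:Gammaf} and the chain rule, \eqref{eq:Gamma} holds with
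\[
\langle\Gamma,w\rangle=\rho_f\langle\Gamma_f,w\rangle+\rho_s\int_S\partial_t\xi\cdot(w\circ y),\qquad\|\Gamma\|_{H^{-1}}\leq C\Upsilon(1+\cH)^{1/2}.
\]
We have $\|\phi\|_{L^2(\Omega)}\leq C$, and the first-order stresses of the solid are bounded by $C\Upsilon$ in $L^2$. Hence~\eqref{eq:visc} and~\eqref{eq:solid} give $\cS(\phi)\geq6\mu\ddt\cG_a-C\Upsilon(1+\cH)^{1/2}$. By Lemma~\ref{lem:test}(b),
\[
\ddt\Big(6\mu\,\cG_a+\int_\Omega\rho u\cdot\phi\Big)\leq C\Upsilon^2(1+\cH)\qquad\text{in }\mathcal D'(t_1,t_2).
\]
Since $|\int_\Omega\rho u\cdot\phi|\leq C$ almost everywhere and $\cG_a$ is continuous, it follows that
\[
\cG_a(t)\leq\cG_a(t_1)+C+C\int_{t_1}^t\Upsilon^2(1+\cH)\qquad\text{for all }t\in[t_1,t_2].
\]
We sum over $a$ and use~\eqref{eq:compare}. As $\int\Upsilon^2\leq C$ by Lemma~\ref{lem:energy}, Gronwall's lemma completes the proof.
\end{proof}

\section{Passage to arbitrary time intervals}\label{sec:final}

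\begin{proof}[Proof of Theorem~\ref{thm:contact}]
Take $\cK$ from Lemma~\ref{lem:energy}, and cover the compact set $\overline\cK$ by finitely many neighborhoods $\cO$ from Lemma~\ref{lem:cover}. This cover has a Lebesgue number, and the solutions have a common modulus of continuity in $C^2$. So there is $\tau>0$ such that, on every time interval of length at most $\tau$, each solution stays in one of these neighborhoods. We have $\cH(y_0)\leq|\partial S|/d_0$. Applying Proposition~\ref{prop:gap} at most $T/\tau+1$ times gives
\[
\cH(y(t))\leq C_*\qquad\text{for all }t\in[0,T'),
\]
where $C_*$ is the same for all solutions under consideration.

By Lemma~\ref{lem:cover}, the $C^2$-closure of $\{y\in\cK\mid\cH(y)\leq C_*\}$ is a compact subset of $\cY$. It is covered by finitely many sets of the form $\cU$, and on each of them $\gap$ has a positive lower bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
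Let $(y,u)$ be a weak solution on $[0,T')$. Almost every $t_1<T'$ is a Lebesgue point of $\rho u\in L^2(0,T';L^2(\Omega))$ at which \eqref{eq:energy} holds. Test functions are continuous in $L^2(\Omega)$. A cut-off in time therefore shows that \eqref{eq:weak} holds on $[0,t_1]$ with the additional term $-\int_\Omega(\rho u\cdot\phi)(t_1)$ on the right. Hence the solution on $[0,t_1]$, followed by any weak solution with initial data $(y(t_1),u(t_1))$, is again a weak solution.

Let $T<\infty$. By Lemma~\ref{lem:energy} and the preceding proof, all states reached in this way before time $T$ have $y(t_1)$ in a fixed $C^2$-compact subset of $\cY$. They also satisfy a fixed bound on $\|y(t_1)\|_{H^k}+\|u(t_1)\|_{L^2}$. A finite covering and Proposition~\ref{prop:local} give a common existence time $T_0>0$ for these states. Restarting each time in the second half of the existence interval, we pass $T$ after finitely many steps. We do this successively for $T=1,2,\dots$ and obtain a weak solution on $[0,\infty)$.
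\end{proof}

\end{document}
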